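# Injective groups and systolic groups have finite asymptotic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every injective metric space of bounded geometry has finite asymptotic dimension. So does every graph with a finite-dimensional tight span, and every systolic complex of bounded degree. Consequently all Helly groups and all systolic groups have finite asymptotic dimension and are exact. This includes Garside groups, Artin groups of spherical, FC or large type, and finitely presented graphical C(6) and C(4)–T(4) small cancellation groups.

## 1. Introduction

A metric space $X$ is *injective* if every 1-Lipschitz map from a subset of a metric space into $X$ has a 1-Lipschitz extension to the whole space. Equivalently [AP], closed balls $B(z_i,r_i)$ have a common point whenever $d(z_i,z_j)\le r_i+r_j$ for all $i,j$. Every metric space $Y$ lies in a smallest injective space, its *tight span* $T(Y)$ [Is]. The *combinatorial dimension* of a space is the supremum of $\dim T(Y)$ over its finite subsets $Y$ [Dr].

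Eppstein [Ep] constructed injective surfaces, including one that approximates the hyperbolic plane, and asked which graphs embed in them. Injective spaces have since become a standard model of nonpositive curvature for groups [La, CCGHO, HO1, HHP]. We show that their large-scale dimension is finite under natural local hypotheses.

A *labelling* of a metric space is a map to an arbitrary set. It has *$r$-multiplicity at most $M$* if it takes at most $M$ values on each subset of diameter at most $r$. Its *mesh* is the supremum of the diameters of its fibres. Gromov's *asymptotic dimension* satisfies $\operatorname{asdim}X<M$ exactly when, for every $r$, there is a labelling of finite mesh and $r$-multiplicity at most $M$.

A space has *bounded geometry* if there is $a>0$ such that, for each $R$, the $a$-separated subsets of balls of radius $R$ have bounded cardinality. Here $a$-separated means that distinct points are at distance at least $a$. A connected graph is *bridged* if its only isometric cycles are triangles. Bridged graphs are exactly the 1-skeleta of systolic complexes.

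A group is *injective* if it acts isometrically, metrically properly and coboundedly on an injective space. It is *systolic* if it acts properly and cocompactly on a systolic complex.

### Previous results

Finite asymptotic dimension was known for several classes of injective groups: hyperbolic groups [Gr], cocompactly cubulated groups [Wr], mapping class groups [BBF], and hierarchically hyperbolic groups [BHS]. Wright's theorem [Wr] covers all finite-dimensional CAT(0) cube complexes. For general injective or Helly groups I know of no earlier proof even of Yu's Property A, which is weaker.

Blufstein, Chepoi, Gui and Osajda proved Property A for bounded-degree systolic complexes that are *fit* [BCGO1]. They proved finite Assouad–Nagata dimension for systolic complexes with *almost flat intervals*, and hence for C(3)–T(6) groups [BCGO2]. They record that even coarse embeddability into Hilbert space is unknown for general systolic groups. In [BCGO2, Section 5] they ask whether systolic groups, and finitely presented graphical C(6) and C(4)–T(4) groups, have finite asymptotic (Assouad–Nagata) dimension.

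### New results

**Theorem A.** *Every injective metric space of bounded geometry has finite asymptotic dimension.*

**Theorem B.** *Every integer-valued metric space of combinatorial dimension at most $n$ has asymptotic dimension less than $8^n(2n+3)$.*

**Theorem C.** *Every bridged graph of bounded degree has finite asymptotic dimension.*

In all three theorems the mesh at scale $r$ is $O(r(\log r)^c)$ as $r\to\infty$, for some constant $c$. Theorem B needs no local finiteness. With $n=2$, it applies to every graph that embeds isometrically in one of Eppstein's surfaces.

**Corollary D.** *Every injective group and every systolic group has finite asymptotic dimension, has Property A (equivalently, is exact), and has Hilbert compression exponent 1. This applies to:*

1. *all Helly groups;*
2. *weak Garside groups of finite type;*
3. *Artin groups of spherical type, FC type or large type;*
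4. *groups with a finite classical or graphical C(6) or C(4)–T(4) presentation.*

This answers the questions quoted above for asymptotic dimension. Their Assouad–Nagata versions, which require mesh $O(r)$, remain open. Our dimension bounds are not sharp.

### Method

Suppose that a map sends each large ball into a set of approximate dimension at most $k$. We shrink such a set by constraints $d(z,\cdot)\le t$, and record the value of $t$ at which it loses a dimension. Nearby points can agree on a suitable $t$, up to eight choices. Projecting to the shrunken set then lowers the approximate dimension to $k-1$. After finitely many rounds, large balls have images of bounded size. Each round costs a factor logarithmic in the diameter of the space, and a general lemma removes this dependence.

## 2. Two lemmas about arbitrary metric spaces

All balls are closed. The first lemma is the agreement step. Its use of interleaved families of sets is in the spirit of [ANWZ].

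**Lemma 2.1.** *Let $Y$ be a metric space, $r>0$, and $N\ge1$ an integer. Put $L=1+\lceil\log_2N\rceil$ and $R=Lr$. Suppose that $h$ assigns an element of $\{1,\dots,N\}$ to each nonempty subset of $Y$, with $h(U)\ge h(U')$ whenever $U\subseteq U'$. Then there is an integer-valued labelling $j$ of $r$-multiplicity at most 8 such that*
$$h(B(y,2R))\le j(y)\le h(B(y,r))\qquad(y\in Y).$$

*Proof.* For $i=0,\dots,L$, let $I_y(i)$ be the set of integers from $h(B(y,R+ir))$ to $h(B(y,R-ir))$. These intervals increase with $i$, and $I_y(0)$ consists of a single integer $p(y)$. If $d(y,y')\le r$ and $i<L$, then $I_y(i)\subseteq I_{y'}(i+1)$. Put
$$a(y)=\max_{0\le i\le L}2^{-i}|I_y(i)|\ge1 .$$
The term $i=L$ is at most $1/2$, so the maximum occurs at some $i<L$. Hence $a(y')\ge a(y)/2$ whenever $d(y,y')\le r$.

Let $q(y)$ be the power of two with $q(y)\le a(y)<2q(y)$. For a maximizing $i$, the interval $I_y(i)$ contains a block of $q(y)$ consecutive integers that includes $p(y)$. Let $j(y)$ be the multiple of $q(y)$ in this block. The required inequalities hold because $i<L$.

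Let $U$ be nonempty of diameter at most $r$, and choose $y\in U$ with $q=q(y)$ minimal. For $y'\in U$ we have $q(y')\in\{q,2q\}$ and $p(y')\in I_y(1)$. Also $|I_y(1)|\le2a(y)<4q$. Thus $j(y')$ is a multiple of $q$ at distance less than $2q$ from $I_y(1)$. There are at most eight such multiples. ∎

The second lemma uses the argument of the finite union theorem [BD]. A related passage between scales appears in [BL].

**Lemma 2.2.** *Let $X$ be a metric space and $M,K,n$ constants. Suppose that for all $r\ge1$ and $\rho\ge2$, every finite subset of diameter at most $\rho$ has a labelling of $r$-multiplicity at most $M$ and mesh at most $Kr(\log_2\rho)^n$. Then, for all large $r$, $X$ has a labelling of $r$-multiplicity at most $M$ and mesh $O(r(\log r)^{nM})$. In particular, $\operatorname{asdim}X<M$.*

*Proof.* An *$r$-chain* is a finite sequence with consecutive distances at most $r$. The classes of points joined by $r$-chains are the *$r$-components*. An *$(r,D)$-colouring* is a colouring with $M$ colours in which the endpoints of every monochromatic $r$-chain are at distance at most $D$.

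*Step 1. For $r\ge1$, a finite subset of diameter at most $\rho$ has an $(r,\Lambda(\rho)r)$-colouring, where $\Lambda(\rho)=2M(K+1)(\log_2\rho)^n$.*

Apply the hypothesis at scale $2Mr$. Let $P_i(y)$ be the set of labels occurring on $B(y,ir)$. Then $|P_0(y)|=1$ and $|P_M(y)|\le M$. Colour $y$ by the least $i\ge1$ with $|P_i(y)|\le i$. By minimality, $P_{i-1}(y)=P_i(y)$.

If $y,y'$ both have colour $i$ and $d(y,y')\le r$, then $P_i(y)=P_{i-1}(y)\subseteq P_i(y')$, and symmetrically. So $P_i$ is constant along an $r$-chain of colour $i$. The chain therefore stays within $Mr$ of one fibre, which gives the bound.

*Step 2. Choose $r_0\ge2$ so that $(7\Lambda(r^4))^M\le r$ for all $r\ge r_0$. If $r\ge r_0$ and a finite set $Y\subseteq X$ has an $(r^2,r^4)$-colouring, then it has an $(r,D(r))$-colouring, where*
$$D(r)=r(7\Lambda(r^4))^M\le r^2 .$$

Write $\Lambda=\Lambda(r^4)$, and let $Y_1,\dots,Y_M$ be the given colour classes. For $1\le s\le r^2$, each $Y_i$ has an $(s,\Lambda s)$-colouring: apply Step 1 separately to its $r^2$-components.

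Put $D_i=r(7\Lambda)^i$. We construct an $(r,D_i)$-colouring of $Y_1\cup\dots\cup Y_i$ by induction, starting with the empty set at $i=0$. Given it for $i<M$, extend it by an $(s,\Lambda s)$-colouring of $Y_{i+1}$, where $s=3D_i\le r^2$. In a monochromatic $r$-chain, successive visits to $Y_{i+1}$ are at distance at most $D_i+2r\le s$. So the endpoints of the chain are at distance at most $\Lambda s+2(D_i+r)\le D_{i+1}$.

*Step 3.* Fix $r\ge r_0$ and a finite set $Y\subseteq X$. For large $i$ and $s=r^{2^i}$, every colouring of $Y$ is an $(s,s^2)$-colouring. Repeated use of Step 2 gives an $(r,D(r))$-colouring of $Y$.

Any failure of this property is witnessed by a finite chain. By compactness of $\{1,\dots,M\}^X$, the whole space has an $(r,D(r))$-colouring. Label each point by its $r$-component within its colour class. ∎

## 3. Approximate dimension in injective spaces

In this section $X$ is injective. A subset is *admissible* if it is a nonempty intersection of balls. For a nonempty bounded set $S$, let $\operatorname{hull}S$ be the intersection of all balls containing $S$. Write $N_\eta(A)=\{x:d(x,A)\le\eta\}$.

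The following standard facts follow directly from the ball characterization of injectivity. We use them freely.

- **(I1)** Any family of pairwise intersecting admissible sets has a common point. Every ball is itself an injective space.
- **(I2)** If $A=\bigcap B(z_i,r_i)$ is admissible, then $N_\eta(A)=\bigcap B(z_i,r_i+\eta)$, and each point of this set is within $\eta$ of a point of $A$. Indeed, for $x$ in the right-hand side, $B(x,\eta)$ meets every $B(z_i,r_i)$ and hence meets $A$. In particular, $N_\eta$ commutes with nonempty intersections of admissible sets.
- **(I3)** If $A,A'$ are admissible and $d(A,A')\le\eta+\eta'$, then $N_\eta(A)$ meets $N_{\eta'}(A')$.

A *$k$-frame of width $w>0$* consists of admissible sets $P_1^\pm,\dots,P_k^\pm$ such that $d(P_i^+,P_i^-)\ge w$ for each $i$, and any two sets with different subscripts intersect.

For admissible $A$, let $w_k(A)$ be the supremum of the widths of $k$-frames all of whose members meet $A$. Set $w_k(A)=0$ if there are none. This quantity is monotone in $A$, and $w_k(A)\le w_1(A)=\operatorname{diam}A$. A small value of $w_{k+1}(A)$ says that $A$ has approximate dimension at most $k$.

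**Lemma 3.1.** *Let $A,W$ be admissible.*

*(a) If $A\subseteq N_\eta(W)$, then $w_k(A)\le w_k(W)+2\eta$.*

*(b) Suppose that $A\subseteq W$ and $w_{k+1}(W)\le\varepsilon$. Let $Q^+,Q^-$ be admissible sets that meet $W$, with $d(Q^+,Q^-)>\varepsilon$ and $A\subseteq N_\eta(Q^+)\cap N_\eta(Q^-)$. Then $w_k(A)\le\varepsilon+2\eta$.*

*Proof.* Take a $k$-frame of width $w>2\eta$ whose members meet $A$. Their $\eta$-neighbourhoods form a frame of width $w-2\eta$. In (a), these neighbourhoods meet $W$. In (b), they meet $W$, $Q^+$ and $Q^-$. If $w-2\eta>\varepsilon$, adding the pair $Q^\pm$ would give $w_{k+1}(W)>\varepsilon$. ∎

The next lemma is a quantitative form of a known criterion for combinatorial dimension [Dr, DL]. Cubes carry the $\ell_\infty$ metric.

**Lemma 3.2.** *If $X$ has a $k$-frame of width $2a$, then it contains an isometric copy of $[0,a]^k$.*

*Proof.* Replace each $P_i^-$ by a neighbourhood so that $d(P_i^+,P_i^-)=2a$. Index $P_i^\pm$ by the point $\pm ae_i$ of $\ell_\infty^k$. Then $d(P_\alpha,P_\beta)\le\|\alpha-\beta\|$ for all indices $\alpha,\beta$.

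For fixed $\alpha$, the sets $N_{\|\alpha-\beta\|}(P_\beta)$ intersect pairwise by (I3). They include $P_\alpha$ itself. Replace $P_\alpha$ by a single common point. This preserves all the inequalities.

Doing this for each index in turn gives a 1-Lipschitz map $\varphi$ on $\{\pm ae_i\}$ with $d(\varphi(ae_i),\varphi(-ae_i))=2a$. Extend it to a 1-Lipschitz map $\ell_\infty^k\to X$.

If $\|x\|\le a/2$, then $\|x\mp ae_i\|=a\mp x_i$. These two numbers sum to $2a$, which forces $d(\varphi(x),\varphi(ae_i))=a-x_i$. Thus $\varphi$ is isometric on $[-a/2,a/2]^k$. ∎

## 4. Lowering the dimension

Let $X$ be a bounded injective space and $Y$ any metric space. Call a map $f:Y\to X$ *$(k,\varepsilon,s)$-flat* if
$$w_{k+1}\big(\operatorname{hull}f(B(y,s))\big)\le\varepsilon\qquad\text{for all }y\in Y.$$
No continuity is assumed. Subsets of $Y$ carry the restricted metric.

**Proposition 4.1.** *Let $k\ge1$ and $\varepsilon,r>0$. Let $N\ge1+\operatorname{diam}X/\varepsilon$ be an integer, and put $L=1+\lceil\log_2N\rceil$ and $R=Lr$. If $f:Y\to X$ is $(k,\varepsilon,3R)$-flat, then there are a labelling $j$ of $Y$ and a map $g:Y\to X$ such that:*

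1. *$j$ has $r$-multiplicity at most 8;*
2. *$g(y)\in\operatorname{hull}f(B(y,2R))$ for all $y$;*
3. *the restriction of $g$ to each fibre of $j$ is $(k-1,21\varepsilon,r)$-flat.*

*Proof.* Rescale $X$ so that $\varepsilon=1$. For an admissible set $S$ and an integer $t\ge0$, define
$$u_{t,S}(z)=\max\{t,\ d(z,S)+1\},\qquad C_t(S)=\bigcap_{z\in X}B(z,u_{t,S}(z)).$$
Call $S$ *$t$-settled* if $S\subseteq C_t(S)$. This means that every distance function is either at most $t$ on $S$, or varies by at most 1 on $S$. Call $S$ *thick* if $w_k(S)>7$.

A $t$-settled set is $(t+1)$-settled. A 0-settled set has diameter at most 1, as one sees by taking $z\in S$, so it is not thick. For $t=N$ we have $u_{N,S}\equiv N$ and $C_N(S)=X$ for every $S$.

For admissible $A$, let $H(A)$ be the least $t\in\{1,\dots,N-1\}$ such that $A$ contains a thick $t$-settled admissible set. If there is no such $t$, put $H(A)=N$. Enlarging $A$ cannot increase $H(A)$. If $1\le t\le H(A)$, then $A$ contains no thick $(t-1)$-settled set.

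In the next two claims, $W$ is admissible and $w_{k+1}(W)\le1$.

**Claim 1.** *If $S\subseteq W$ is thick and $t$-settled, then $u_{t,W}\le u_{t,S}\le u_{t,W}+1$.*

The first inequality is clear. Suppose that the second fails at $z$. Then $u_{t,S}(z)=d(z,S)+1$ and $d(z,S)>d(z,W)+1$. Choose $\delta\in(1,2]$ with $\delta\le d(z,S)-d(z,W)$.

The ball $Q^-=B(z,d(z,S)-\delta)$ meets $W$ and has distance at least $\delta$ from $Q^+=S$. Since $S$ is $t$-settled, $S\subseteq N_3(Q^-)$. Lemma 3.1(b) gives $w_k(S)\le7$, a contradiction.

**Claim 2.** *Let $E\subseteq A\subseteq W$ be admissible and $1\le t\le H(A)$. If $E\subseteq B(z,u_{t,W}(z)+3)$ for all $z$, then $w_k(E)\le15$.*

Suppose that $w_k(E)>15$, and put $v=u_{t-1,E}$. Since $u_{t,W}\le v+1$, we have $E\subseteq B(z,v(z)+4)$ for all $z$.

Each ball $Q_z=B(z,v(z)-1)$ meets $E$, and $E\subseteq N_5(Q_z)$. If two of these balls were at distance greater than 1, Lemma 3.1(b) would give $w_k(E)\le11$. So the balls $B(z,v(z))$ intersect pairwise. They also meet $E$. Hence
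$$S=E\cap\bigcap_zB(z,v(z))$$
is nonempty and admissible. It is $(t-1)$-settled because $v\le u_{t-1,S}$.

By (I2), $E\subseteq N_4(S)$. Lemma 3.1(a) gives $w_k(S)\ge w_k(E)-8>7$. Thus $S$ is thick, contradicting $t\le H(A)$.

**Construction of $j$ and $g$.** Write $A_y(s)=\operatorname{hull}f(B(y,s))$. Apply Lemma 2.1 to $h(U)=H(\operatorname{hull}f(U))$. This gives a labelling $j$ satisfying (1), with
$$H(A_y(2R))\le j(y)\le H(A_y(r)).$$
If $j(y)<N$, choose a thick $j(y)$-settled set $S_y\subseteq A_y(2R)$. If $j(y)=N$, take $S_y=\{f(y)\}$. In both cases $C_y=C_{j(y)}(S_y)$ is admissible and contains $S_y$.

Consider $C_y$ together with all admissible sets that contain $f(y)$ and meet $C_y$. These sets intersect pairwise. By (I1), we can choose $g(y)\in C_y$ such that
$$g(y)\text{ lies in every admissible set that contains }f(y)\text{ and meets }C_y.\tag{4.1}$$
One such set is $A_y(2R)$, which proves (2).

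**Proof of (3).** Fix $y$ and put
$$t=j(y),\qquad A=A_y(r),\qquad W=A_y(3R),\qquad C=C_y .$$
Then $w_{k+1}(W)\le1$ and $t\le H(A)$. Define
$$\delta=d(A,C),\qquad D=N_\delta(A)\cap W,\qquad F=D\cap C .$$
The sets $N_\delta(A)$, $W$ and $C$ intersect pairwise, so $F$ is nonempty.

Let $y'\in B(y,r)$ have $j(y')=t$. Both $S_y$ and $S_{y'}$ lie in $W$. By Claim 1, or trivially if $t=N$, both $u_{t,S_y}$ and $u_{t,S_{y'}}$ lie between $u_{t,W}$ and $u_{t,W}+1$. So (I2) gives
$$C\subseteq N_1(C_{y'})\qquad\text{and}\qquad C_{y'}\subseteq N_1(C).$$
Since $D$ meets $C$, the admissible set $N_1(D)$ meets $C_{y'}$. It also contains $f(y')$. Applying (4.1) at $y'$ gives
$$g(y')\in N_1(D)\cap N_1(C)=N_1(F).$$
The set $N_1(F)$ is admissible and does not depend on $y'$. By Lemma 3.1(a), it suffices to prove $w_k(F)\le19$.

If $\delta\ge2$, apply Lemma 3.1(b) to $F$ with $Q^+=N_{\delta-2}(A)$, $Q^-=C$ and $\eta=2$. This gives $w_k(F)\le5$.

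If $\delta<2$, put $E=A\cap N_2(C)$. This set is admissible, and $F\subseteq N_2(E)$. Since $u_{t,S_y}\le u_{t,W}+1$, Claim 2 applies to $E$. Hence $w_k(F)\le w_k(E)+4\le19$. ∎

**Proposition 4.2.** *Let $X$ be a bounded injective space with $w_{n+1}(X)\le\varepsilon$, where $\varepsilon>0$. Put $N=1+\lceil\operatorname{diam}X/\varepsilon\rceil$ and $L=1+\lceil\log_2N\rceil$. Suppose that $X$ has a labelling $\mu$ of $21^n\varepsilon$-multiplicity at most $m$ and mesh at most $b$. Then, for every $r>0$, it has a labelling of $r$-multiplicity at most $8^nm$ and mesh at most $2(3L)^nr+b$.*

*Proof.* We prove the following statement by induction on $k$. If $\varepsilon'\ge\varepsilon$ and $f:Y\to X$ is $(k,\varepsilon',(3L)^kr)$-flat, then there are a labelling $\lambda$ of $r$-multiplicity at most $8^k$ and a map $g:Y\to X$ such that:

- $g(y)\in\operatorname{hull}f(B(y,(3L)^kr))$ for all $y$;
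- $d(g(y),g(y'))\le21^k\varepsilon'$ whenever $d(y,y')\le r$ and $\lambda(y)=\lambda(y')$.

For $k=0$, take $\lambda$ constant and $g=f$. This works because $w_1$ is the diameter.

For $k\ge1$, apply Proposition 4.1 at scale $s=(3L)^{k-1}r$, obtaining a labelling $j$ and a map $f'$. Apply the induction hypothesis to $f'$ on each fibre of $j$. Label a point by its value of $j$ together with its label within that fibre. The multiplicities multiply, and $g(y)$ lies in $\operatorname{hull}f(B(y,s+2Ls))$. Since $s+2Ls\le3Ls$, this completes the induction.

Now take $k=n$, $\varepsilon'=\varepsilon$, $Y=X$ and $f=\mathrm{id}$. Then $d(x,g(x))\le(3L)^nr$ for all $x$. The labelling $x\mapsto(\lambda(x),\mu(g(x)))$ has the required multiplicity and mesh. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** Let $a$ be as in the definition of bounded geometry. The vertices of $[0,a]^k$ form an $a$-separated set of $2^k$ points and diameter $a$. So, for some $n$, the space $X$ contains no isometric copy of $[0,a]^{n+1}$.

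Put $\varepsilon=2a$. Each ball $X'$ of $X$ is injective, and Lemma 3.2 applied to $X'$ gives $w_{n+1}(X')\le\varepsilon$.

Choose a maximal $a$-separated subset of $X$. Label each point of $X$ by an element of this subset within distance $a$. This labelling has mesh at most $2a$. By bounded geometry, its $21^n\varepsilon$-multiplicity is at most some finite $m$.

A nonempty subset of diameter at most $\rho$ lies in a ball of radius $\rho$. Apply Proposition 4.2 to this ball. For $\rho\ge2$ we have $L=O(\log\rho)$, so the hypothesis of Lemma 2.2 holds with $M=8^nm$. ∎

**Proof of Theorem B.** Let $Y$ be a nonempty finite subset. Recall [Is, Dr] that $T(Y)$ consists of the functions $f:Y\to\mathbb R$ such that
$$f(z)+f(z')\ge d(z,z')\quad\text{for all }z,z',$$
and every $z$ has some $z'$ for which equality holds. With the supremum metric, it is an injective polyhedral complex containing $Y$ isometrically. Its diameter is $\operatorname{diam}Y$. Since $\dim T(Y)\le n$, Lemma 3.2 gives $w_{n+1}(T(Y))=0$.

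Each $f\in T(Y)$ takes at most $2n+2$ values modulo 1 (compare [La]). Otherwise there are distinct $\alpha_0,\dots,\alpha_n\in(0,\frac12)$ such that $f$ takes a value congruent to $\alpha_i$ or $-\alpha_i$ for each $i$. Add $s_i$ to the values congruent to $\alpha_i$, and subtract $s_i$ from those congruent to $-\alpha_i$. Distances are integers, so this preserves every equality $f(z)+f(z')=d(z,z')$. For small $s_i$ it also preserves the strict inequalities. We obtain an $(n+1)$-dimensional cube in $T(Y)$, a contradiction.

Put $m=2n+3$. Each residue modulo 1 is at distance less than $1/(2m)$ from at most one of $0,\frac1m,\dots,\frac{m-1}m$. We can therefore choose $\theta(f)$ among these numbers so that all values of $f-\theta(f)$ are at distance at least $1/(2m)$ from $\mathbb Z$. Label $f$ by
$$\big(\theta(f),\ \lfloor f-\theta(f)\rfloor\big).$$
This labelling has mesh at most 1. On a set of diameter at most $1/(4m)$, the first entry determines the second. So its $1/(4m)$-multiplicity is at most $m$.

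Apply Proposition 4.2 to $T(Y)$ with $\varepsilon=21^{-n}/(4m)$, and restrict the resulting labelling to $Y$. Lemma 2.2 now applies with $M=8^nm$. ∎

## 6. Bridged graphs

Let $X$ be a bridged graph, identified with its vertex set. A subset is *convex* if it contains every geodesic between any two of its vertices. Write $\operatorname{conv}$ for convex hull. We use four published facts, all recalled in [BCGO1, Section 3.1].

- **(B1)** Balls are convex [FJ, SC]. In particular, they are themselves bridged.
- **(B2)** Let $\sigma$ be a clique whose vertices are at distance $\ell\ge1$ from a vertex $o$. Then the common neighbours of $\sigma$ at distance $\ell-1$ from $o$ form a nonempty clique [JS].
- **(B3)** For vertices $o,x$ and $0\le\ell\le d(o,x)$, the *level* $B(o,\ell)\cap B(x,d(o,x)-\ell)$ is convex and induces a chordal graph [OPrz].
- **(B4)** Connected chordal graphs are $(1,2)$-quasi-isometric to trees [BCD], and hence are uniformly hyperbolic.

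By (B4), fix an integer $\delta\ge1$ such that, in every connected chordal graph, each vertex on a side of a geodesic quadrilateral is within $\delta$ of a vertex on another side.

We first map large balls into levels. This step rests on the convergence of normal clique paths to intervals, established in [BCGO1]. We include a proof of the form we need.

**Lemma 6.1.** *For each integer $s\ge1$ there are a labelling $m$ of $s$-multiplicity at most 2 and a map $f:X\to X$ with $d(x,f(x))\le5s$, such that for every $x$ the set*
$$\{f(x'):d(x,x')\le s,\ m(x')=m(x)\}$$
*lies in a level.*

*Proof.* Fix $o$ and write $|x|=d(o,x)$. Write $v\preceq x$ if $v$ lies on a geodesic from $o$ to $x$. This relation is transitive. For cliques, $\sigma\preceq\tau$ means that it holds for all $v\in\sigma$ and $x\in\tau$.

Let $\pi$ be the operation on cliques given by (B2). It reverses inclusions, and $\pi(\sigma)\preceq\sigma$. Put $\sigma_x(\ell)=\pi^{|x|-\ell}(\{x\})$ for $0\le\ell\le|x|$.

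Let $x,x'$ be adjacent, and consider $\ell\le\min(|x|,|x'|)$. If $|x'|=|x|-1$, then $x'\in\pi(\{x\})$, so $\sigma_x(\ell)$ and $\sigma_{x'}(\ell)$ are always nested. The case $|x|=|x'|-1$ is symmetric. If $|x|=|x'|$, both cliques contain $\pi^{|x|-\ell}(\{x,x'\})$ whenever $|x|-\ell$ is odd.

In all cases the two cliques intersect for at least one of any two consecutive values of $\ell$. Using a common vertex at height $\ell-1$ or $\ell-2$, we get
$$\sigma_{x'}(\ell-3)\preceq\sigma_x(\ell)\qquad(3\le\ell\le\min(|x|,|x'|)).\tag{6.1}$$

Set $m(x)=\max\{0,s(\lfloor|x|/s\rfloor-4)\}$, and choose $f(x)\in\sigma_x(m(x))$. The multiplicity and displacement bounds are immediate.

Suppose that $e=d(x,x')\le s$ and $m(x)=m(x')=\ell$. If $\ell=0$, then $f(x')=o$. Otherwise, every vertex of a geodesic from $x$ to $x'$ has height at least $\ell+3s$. For $e\ge1$, applying (6.1) along this geodesic gives $\sigma_{x'}(\ell)\preceq\sigma_x(\ell+3e)$. In every case $f(x')\preceq x$ and $|f(x')|=\ell$, so $f(x')$ lies in the level determined by $o$, $x$ and $\ell$. ∎

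**Lemma 6.2.** *Let $W\subseteq X$ be convex and chordal. If $c$ lies on a geodesic between $a,b\in W$, then for every $z\in X$,*
$$d(z,c)\le\max\{d(z,a)-d(a,c),\ d(z,b)-d(b,c),\ d(z,W)\}+2\delta .$$

*Proof.* We first show that any $x\in W$ with $e=d(z,x)>d(z,W)$ has a neighbour in $W$ that is closer to $z$. Choose $p\in W$ nearest to $x$ subject to $d(z,p)<e$. By (B1), all vertices other than $p$ on a geodesic from $x$ to $p$ have distance exactly $e$ from $z$.

Suppose that this geodesic has length at least two and ends with $v,v',p$. By (B2), $v$ and $v'$ have a common neighbour $w$ with $d(z,w)=e-1$. We have $w\ne p$, and (B2) applied to $\{v'\}$ shows that $w$ is adjacent to $p$. So $v,w,p$ is a geodesic, and $w\in W$. But $w$ is nearer to $x$ than $p$ is, a contradiction.

Hence there are geodesics in $W$ from $a$ and $b$ to vertices $a^*,b^*$ of the convex set $P=W\cap B(z,d(z,W))$, along which the distance to $z$ drops at every step. The vertex $c$ is within $\delta$ of a vertex $c'$ on $[a,a^*]$, $[b,b^*]$ or $[a^*,b^*]$. In the first case,
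$$d(z,c)\le d(z,a)-d(a,c')+\delta\le d(z,a)-d(a,c)+2\delta .$$
The second case is symmetric. In the third case, $c'\in P$. ∎

The next result is the analogue of Proposition 4.1 for $k=1$.

**Proposition 6.3.** *Let $X$ be a bounded bridged graph and $N=\operatorname{diam}X+3\delta$. For $r>0$, put $R=(1+\lceil\log_2N\rceil)r$. Let $Y$ be a metric space and $f:Y\to X$ a map such that $\operatorname{conv}f(B(y,3R))$ is chordal for every $y$. Then there are a labelling $j$ of $r$-multiplicity at most 8 and a map $g:Y\to X$ such that:*

1. *$g(y)\in\operatorname{conv}f(B(y,2R))$ for all $y$;*
2. *$d(g(y),g(y'))<38\delta$ whenever $d(y,y')\le r$ and $j(y)=j(y')$.*

*Proof.* For nonempty $S$, now put
$$u_{t,S}(z)=\max\{t,\ d(z,S)+3\delta\},\qquad C_t(S)=\bigcap_zB(z,u_{t,S}(z)).$$
Again call $S$ *$t$-settled* if $S\subseteq C_t(S)$. Call a geodesic *long* if its length is at least $12\delta$. No long geodesic is 0-settled, and $u_{N,S}\equiv N$ for all $S$.

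Let $H(A)$ be the least $t\in\{1,\dots,N-1\}$ such that $A$ contains a long $t$-settled geodesic, or $N$ if there is none. Write $A_y(s)=\operatorname{conv}f(B(y,s))$. Lemma 2.1 gives a labelling $j$ of $r$-multiplicity at most 8 with
$$H(A_y(2R))\le j(y)\le H(A_y(r)).$$

If $j(y)<N$, choose a long $j(y)$-settled geodesic $S_y\subseteq A_y(2R)$. Otherwise put $S_y=\{f(y)\}$. Let $C_y=C_{j(y)}(S_y)$. Choose a geodesic from $f(y)$ to a vertex of $S_y$, and let $g(y)$ be its first vertex in $C_y$. Then (1) holds by convexity.

To prove (2), let $d(y,y')\le r$ and $j(y)=j(y')=t$. Put $W=A_y(3R)$ and $u=u_{t,W}$. For $S=S_y$ or $S=S_{y'}$ we have $S\subseteq W$, and we claim that
$$u\le u_{t,S}\le u+2\delta.\tag{6.2}$$
Only the upper bound needs proof, and only when $t<N$ and $u_{t,S}(z)>t$. In that case $d(z,\cdot)\le d(z,S)+3\delta$ on $S$. Apply Lemma 6.2 at a vertex of $S$ at distance at least $6\delta$ from both ends. It gives
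$$d(z,S)\le\max\{d(z,S)-\delta,\ d(z,W)+2\delta\}.$$
So $d(z,S)\le d(z,W)+2\delta$, proving (6.2).

Lemma 6.2 also has the following direct consequence.

**(∗)** Suppose that $a,b\in W$ satisfy $d(z,a),d(z,b)\le u(z)+2\delta$ for all $z$. If $c$ lies on a geodesic $[a,b]$ at distance at least $6\delta$ from both ends, then $d(z,c)\le u(z)-\delta$ for all $z$.

Put $p=g(y)$ and $p'=g(y')$, and suppose that $d(p,p')\ge38\delta$. On a geodesic $[p,p']$, choose $c$ at distance $6\delta$ from $p$ and $c'$ at distance $6\delta$ from $p'$. By (6.2) and (∗), both lie in $B(z,u(z)-\delta)$ for all $z$.

Consider the quadrilateral $f(y),p,p',f(y')$ in $W$, using the geodesics that defined $p$ and $p'$. There are vertices $e,e'$ on its other three sides within $\delta$ of $c,c'$, respectively. They lie in every ball $B(z,u(z))$, so they lie in $C_y\cap C_{y'}$. Neither equals $p$ or $p'$.

The side $[f(y),p]$ meets $C_y$ only in $p$, and $[f(y'),p']$ meets $C_{y'}$ only in $p'$. Thus $e,e'$ lie on $[f(y),f(y')]\subseteq A_y(r)$. Moreover, $d(e,e')\ge24\delta$.

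Remove length $6\delta$ from each end of $[e,e']$. What remains is a long geodesic $S\subseteq A_y(r)$. By (∗), its vertices satisfy $d(z,\cdot)\le u(z)-\delta\le u_{t-1,S}(z)$ for all $z$. So $S$ is $(t-1)$-settled, contradicting $t\le H(A_y(r))$. ∎

**Proof of Theorem C.** Let $V$ bound the number of vertices in a ball of radius $38\delta$. Fix $r\ge1$ and $\rho\ge2$. A nonempty subset of diameter at most $\rho$ lies in a ball $X'$ of radius $\rho$, which is convex and bridged. We work in $X'$.

Take $R=O(r\log\rho)$ as in Proposition 6.3. Apply Lemma 6.1 with $s=\lceil3R\rceil$ to obtain $m$ and $f$. By (B3), Proposition 6.3 applies to the restriction of $f$ to each fibre of $m$. It gives $j$ and $g$ on each fibre.

Label $x$ by $(m(x),j(x),g(x))$. This labelling has $r$-multiplicity at most $16V$. Balls are convex, so $d(x,g(x))\le2R+5s$. The mesh is therefore $O(r\log\rho)$, and Lemma 2.2 gives $\operatorname{asdim}X<16V$. ∎

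## 7. Proof of Corollary D

An injective space is geodesic, and a metrically proper cobounded action forces it to have bounded geometry. A systolic group acts properly and cocompactly on a bridged graph of bounded degree. In both cases the group is finitely generated and quasi-isometric to the space. Theorems A and C therefore give finite asymptotic dimension. This implies Property A [HR], which for these groups is equivalent to exactness [Oz].

For the compression exponent, use the $(r,D(r))$-colourings from Lemma 2.2 with $r=2^i\ge r_0$. For each colour $c$, define an $\ell_2$-valued map
$$\Phi_{i,c}(x)=\big(\max\{0,\ r/2-d(x,U)\}\big)_U,$$
where $U$ runs over the $r$-components of that colour. At most one coordinate is nonzero at each point, so the map is 2-Lipschitz. If $x$ has colour $c$ and $d(x,x')\ge D(r)+r$, then $\|\Phi_{i,c}(x)-\Phi_{i,c}(x')\|\ge r/2$.

Fix a base point $o$. The map $\Phi=\bigoplus_{i,c}i^{-1}(\Phi_{i,c}-\Phi_{i,c}(o))$ is Lipschitz. Since $D(r)/r$ is bounded by a power of $\log r$, there is a constant $C$ such that
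$$\|\Phi(x)-\Phi(x')\|\ge\frac{d(x,x')}{(\log d(x,x'))^{C}}$$
for all sufficiently distant $x,x'$. Thus the Hilbert compression exponent is 1.

It remains to check the listed examples. Helly groups are injective, and finitely presented classical and graphical C(4)–T(4) groups are Helly [CCGHO]. Weak Garside groups of finite type and FC-type Artin groups, including those of spherical type, are Helly [HO1]. Large-type Artin groups are systolic [HO2]. So are finitely presented C(6) groups, by Wise in the classical case and by [OPry] in the graphical case. ∎

Hierarchically hyperbolic groups are injective [HHP], so Theorem A also gives a new proof of finiteness for these groups, and in particular for mapping class groups.
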